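\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\{0,1\}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\Ins}{\mathsf{Insert}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\sat}{sat}
\DeclareMathOperator{\ent}{ent}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\IP}{IP}

\title{Beyond the Exponent $O(n/k)$ for Depth-3 Circuits\\ of Constant Bottom Fan-in}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A $\Sigma_3^k$-circuit is a disjunction of $k$-CNFs. For large constant $k$, the best known lower bound for a function in $\mathsf P$ is $2^{(\pi^2/6-o(1))n/k}$, due to Paturi, Pudl\'ak, Saks, and Zane (FOCS'98). The recent $2^{\omega(\sqrt n)}$ lower bounds for unrestricted depth-3 circuits do not improve it. We replace $\pi^2/6$ by a factor that tends to infinity with $k$.
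\begin{itemize}
\item One function in $\mathsf P$ requires $\Sigma_3^k$-circuits of size
\[
2^{\Omega\left(\frac nk\cdot\frac{\log\log k}{\log\log\log k}\right)}
\]
for every sufficiently large constant $k$.
\item The same exponent holds in a correlation bound against $k$-CNFs. It therefore also gives average-case lower bounds for decision trees that query arbitrary functions of $k$ variables.
\end{itemize}
The main tool is an entropy theorem: on a dense subset of the cube, the outputs of many decision lists of linear total width cannot form an error-correcting code.
\end{abstract}

\section{Introduction}

A $\Sigma_3^k$-circuit is an $\mathrm{OR}\circ\mathrm{AND}\circ\mathrm{OR}$ circuit whose bottom gates read at most $k$ literals. We write $s_3^k(f)$ for the least top fan-in of such a circuit for $f$, that is, the least number of $k$-CNFs whose disjunction is $f$. For constant $k$, almost all functions of $n$ variables have $s_3^k(f)\ge2^{n-o(n)}$. This is even true of almost all degree-2 polynomials over $\bbF_2$~\cite{IPZ}. The problem is to find a hard function that is \emph{explicit}, by which we mean computable in polynomial time.

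The case of constant $k$ bears on general circuits. By Valiant's depth reduction~\cite{Val}, a function with $s_3^k(f)\ge 2^{cn}$ for a fixed $c>0$ and every constant $k$ has no series-parallel circuits of linear size. By a theorem of Golovnev, Kulikov, and Williams~\cite{GKW}, a function with $s_3^{16}(f)\ge2^{n-o(n)}$ needs unrestricted circuits of size $3.9n-o(n)$.

\subsection{The exponent $n/k$}

For $k=2$ there are explicit bounds of $2^{n-o(n)}$~\cite{PSZ}. For large constant $k$, all known bounds have the form $2^{O(n/k)}$. The Switching Lemma~\cite{Has} gives $2^{\Omega(n/k)}$ for parity, and Paturi, Pudl\'ak, and Zane~\cite{PPZ} found the exact exponent $n/k$. Paturi, Pudl\'ak, Saks, and Zane~\cite{PPSZ} raised it to $(\pi^2/6-o(1))n/k$ using error-correcting codes.

Frankl, Gryaznov, and Talebanfard~\cite{FGT} approached the problem through projections and affine spaces inside sets of satisfying assignments. They obtained results for $k=2,3$, and argued that further progress needs new structural information about $k$-CNFs. Majority was another candidate. It has an extra factor $\log k$ in an oblivious model~\cite{LRT}, but a construction of Lecomte and Ramakrishnan~\cite{LR} gives it $\Sigma_3^k$-circuits of size $2^{O(n/k)}$. Gurumukhani et al.~\cite{GKPRST} review the present situation and single out the improvement of the constant in~\cite{PPSZ} as a central challenge. (Fast satisfiability algorithms, such as the one announced in~\cite{ETH}, lead by known routes~\cite{Wil,JMV} to hard functions in classes like $\mathsf{E}^{\mathsf{NP}}$, and not in $\mathsf P$.)

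\paragraph*{Growing bottom fan-in.}
OpenAI~\cite{OAI} recently proved a $2^{\omega(\sqrt n)}$ lower bound for unrestricted depth-3 circuits. It was improved by Chukhin~\cite{Chu}, and then to $2^{\Omega(\sqrt{n\log n})}$ by Li and Zhong~\cite{LZ}. These proofs have two steps. First, a random restriction leaving $m\approx bn/k$ variables turns a $k$-CNF into a signed combination of $b$-CNFs. Second, a union bound over sparse or otherwise succinct $b$-CNFs shows that none of them correlates with the restricted function. The gain over the exponent $n/k$ is of order $b$.

The union bound costs at least $m\log m$ bits, and the input supplies only $n$ random bits to pay for it. So the method needs $k$ to be larger than $\log n$. For constant $k$, the restricted formula has enough room to encode all the fixed variables.

\subsection{Our contributions}

Throughout, logarithms are binary and
\[
\beta(k)=\frac{\log\log k}{\log\log\log k}.
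\]

\begin{theorem}\label{thm:main}
There are constants $c>0$ and $k_0$ and a polynomial-time computable family $f_n\colon\Q^n\to\Q$ such that, for all $k\ge k_0$ and $n\ge4k^2$,
\[
s_3^k(f_n)\ge 2^{c\,\beta(k)\,n/k}.
\]
\end{theorem}

In particular, for every $K$ there is a constant $k$ with $s_3^k(f_n)\ge2^{Kn/k}$ for all large $n$. The theorem is new for $k=O(\log n)$. For $k\ge\log^2n$, the method of~\cite{LZ} gives a larger gain. Our $k_0$ is very large, and we obtain nothing new for small values such as $k=3$.

Theorem~\ref{thm:main} follows from a correlation bound for a function $f_{n,\ell}$ of $3n$ variables, defined in Section~\ref{sec:function}. We view CNFs as $\Q$-valued functions and write $\langle g,g'\rangle=\E[gg']$, under the uniform distribution.

\begin{theorem}\label{thm:corr}
There are constants $c>0$ and $k_0$ such that for all $k\ge k_0$ and $n\ge k^2$ there is an $\ell\le n$ of the form $2\cdot3^t$ for which every $k$-CNF $F$ satisfies
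\[
\bigl|\langle F,(-1)^{f_{n,\ell}}\rangle\bigr|\le2^{-c\,\beta(k)\,n/k}.
\]
\end{theorem}

This also applies to the $k$-local decision trees studied by Golovnev and Gurumukhani~\cite{GG}, in which each node queries an arbitrary function of $k$ variables. The inputs reaching a leaf are the solutions of a $k$-CNF. Hence a tree with $S$ leaves has correlation at most $S\cdot2^{-c\beta(k)n/k}$ with $f_{n,\ell}$. For constant $k$, the depth lower bounds known in this model were $O(n/k)$.

\paragraph*{The argument.}
The input of $f_{n,\ell}$ has two parts, $x$ and $y$. After most of $x$ is fixed, distinct values of $y$ give nearly orthogonal functions of the remaining $m$ variables. Suppose that for many $y$ this function correlates with a $b$-CNF $\Phi_y$ that has $b^{O(b)}m$ clauses. Then $y\mapsto\Phi_y$ behaves like an error-correcting code: even if a small fraction of the clauses is erased, few values of $y$ remain possible.

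On the other hand, each clause of $\Phi_y$ comes from a clause of the original formula, which is switched on by at most $k$ bits of $y$. We show that such a map cannot be a code, although it may be injective. There are three ingredients.
\begin{itemize}
\item \emph{Decision lists} (Section~\ref{sec:lists}). Given many decision lists of total width $O(n)$, every dense set has an exponentially large subset on which nearly all of the lists are constant. This replaces the union bound.
\item \emph{Sparsification} (Section~\ref{sec:sparse}). We prove a form of the Sparsification Lemma~\cite{IPZ,CIP} in which each output clause is read off a decision list, given a short advice string.
\item \emph{Width reduction} (Section~\ref{sec:width}). We round the signed expansion of~\cite{OAI}, so that one subformula serves many values of $y$ at once.
\end{itemize}
All three are proved in full.

\section{Decision lists on dense sets}\label{sec:lists}

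A \emph{pattern} is a set of literals on distinct variables. We identify an assignment with the pattern of its true literals. Thus $c\subseteq x$ means that $x$ makes all literals of $c$ true. We write $H$ for Shannon entropy and $h$ for the binary entropy function.

\begin{definition}
A \emph{decision list of width $k$} is a sequence $Y$ of patterns of size at most $k$, called terms. Its value $Y(x)$ is the position of the first term contained in $x$, and is undefined if there is no such term.
\end{definition}

\begin{theorem}\label{thm:lists}
There is an absolute constant $C$ with the following property. Let $L\ge2$, $0<\eta\le1/2$, and $\psi=2^{-(L/\eta)^C}$. Let $B\subseteq\Q^n$ have size at least $2^{(1-\psi)n}$. Let $Y_1,\dots,Y_M$ be decision lists of width $k$ that are defined on $B$, where $1/\psi\le M\le Ln/k$. Then there is a set $B'\subseteq B$ of size at least $2^{\psi n}$ on which all but at most $\eta M$ of the lists are constant.
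\end{theorem}

The lists may read each variable $L$ times, so together they may determine the input. We reveal their values in small random batches, and show that each batch removes at most half of a suitable measure of the remaining uncertainty.

Let $X$ be uniform on $B$. Give each list an independent exponential random time of mean one. Let $I_\tau$ be the set of lists whose time is at most $\tau$, and put
\[
W_\tau=\bigl(I_\tau,(Y_i(X))_{i\in I_\tau}\bigr).
\]
Independently, let $T_p\subseteq[n]$ contain each coordinate with probability $p$. For $j\in T_p$ put $q_j=\Pr[X_j=1\mid W_\tau,T_p,X_{\overline{T_p}}]$, and define
\[
\ent(\tau,p)=\frac1{pn}\E\sum_{j\in T_p}h(q_j),\qquad
\err(\tau,p)=\frac1{pn}\E\sum_{j\in T_p}\min(q_j,1-q_j).
\]
These are the conditional entropy of a random coordinate and the error of the best guess for it, when $W_\tau$ is known and each other coordinate is erased with probability $p$. Hence both are non-decreasing in $p$. By concavity of $h$,
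\begin{equation}\label{eq:compare}
2\err\le\ent\le h(\err)\le2\err\log(1/\err).
\end{equation}
Give the coordinates independent uniform labels in $[0,1]$, let $T_p$ be the set of those with label at most $p$, and expose them in decreasing order of label. The chain rule gives
\begin{equation}\label{eq:area}
H(X\mid W_\tau,T_p,X_{\overline{T_p}})=n\int_0^p\ent(\tau,p')\,dp'.
\end{equation}
This is the area theorem of coding theory (see~\cite{MMU}). As in the pinning lemma~\cite{Mon}, it lets us find an erasure rate at which the erased coordinates are nearly independent. From there we extract a random subcube on which $X$ has almost full entropy. For an integer $r\ge2$ put $K_r=(40r)^{40r^2}$.

\begin{lemma}\label{lem:subcube}
Suppose that $\err(\tau,p_0)\ge2^{-r}$ and $K_rp_0\le1$. Then there are $p\in[p_0,K_rp_0]$ and a random set $U\subseteq T_p$, generated from $(X,W_\tau,T_p)$ and fresh randomness, such that:
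\begin{enumerate}
\item $\mu:=\E|U|\ge2^{1-r}pn$;
\item $U$ contains no coordinate whose value is determined by the value of $W_\tau$;
\item $H(X\mid W_\tau,T_p,U,X_{\overline U})\ge0.95\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
We omit $\tau$ from $\ent$ and $\err$. Put $\delta=1/(40r)$. Among the values $p=\delta^{-i}p_0$ with $1\le i\le r/\delta$, there is one with $\ent(\delta p)\ge(1-\delta)\ent(p)$. Otherwise $\ent(K_rp_0)\ge e^r2^{1-r}>1$. Fix this $p$, and put $T=T_p$ and $\mu=2pn\err(p)\ge2^{1-r}pn$.

Let $P$ be the law of $X_T$ given $(W_\tau,T,X_{\overline T})$, and let $P'$ be the product of its marginals. Their relative entropy is $D(P\|P')=\sum_{j\in T}h(q_j)-H(P)$. By~\eqref{eq:area} and~\eqref{eq:compare},
\[
\E D(P\|P')\le pn\ent(p)-(1-\delta)pn\ent(\delta p)
\le2\delta pn\ent(p)\le4\delta r\,pn\err(p)=\mu/20.
\]
Put each $j\in T$ into $U$ independently, with probability $\min(q_j,1-q_j)/q_j$ if $X_j=1$, and with probability $\min(q_j,1-q_j)/(1-q_j)$ if $X_j=0$. Then $\E|U|=\mu$, and coordinates with $q_j\in\Q$ are never chosen.

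If $X_T$ had law $P'$, then $X_U$ would be uniform given $(U,X_{T\setminus U})$. Adjoining $U$ by the same rule to $P$ and to $P'$ does not change their relative entropy. The chain rule for relative entropy therefore gives
\[
\mu-H(X_U\mid W_\tau,T,U,X_{\overline U})\le\E D(P\|P')\le\mu/20.\qedhere
\]
\end{proof}

The next proof uses the fact that the value of a decision list can be recovered from any part of the input that contains its first true term. This is the decoding step in encoding proofs of the Switching Lemma, and was used for decision lists by Lovett, Wu, and Zhang~\cite{LWZ}.

\begin{lemma}\label{lem:step}
Suppose that $\err(\tau,p_0)\ge2^{-r}$ and $K_rp_0\le1$. Then $\err(\tau',K_rp_0)\ge2^{-r-1}$ in each of the following cases:
\begin{enumerate}
\item[(a)] $\tau=0$, $r=2$, and $\tau'=1/(200L)$;
\item[(b)] $0<\tau\le r$, $r\ge\ln L$, and $\tau'=(1+\frac1{300r})\tau$.
\end{enumerate}
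\end{lemma}

\begin{proof}
Take $p$, $U$, and $\mu$ from Lemma~\ref{lem:subcube}. Say that a list \emph{reads} $j$ if its first term contained in $X$ has a literal on $j$. Let $\lambda_j$ be the number of lists that read $j$, so that $\sum_j\lambda_j\le Ln$. Let $I'=I_{\tau'}\setminus I_\tau$, and let $R$ be the set of coordinates in $U$ read by some list in $I'$. Given $I_\tau$, the set $I'$ is independent of $(X,T_p,U)$ and contains each list with probability at most $\tau'-\tau$. Hence
\[
\E|R|\le(\tau'-\tau)\E\sum_{j\in U}\lambda_j.
\]
In case (a), the last expectation is at most $pLn\le2L\mu$. In case (b), note that $j\in U$ requires that $j\in T_p$ and that no list in $I_\tau$ reads $j$. Given $X$, this has probability $pe^{-\tau\lambda_j}$. Splitting according to whether $\lambda_j\le2r/\tau$, we get
\[
\E\sum_{j\in U}\lambda_j\le\frac{2r}\tau\mu+pLn\,e^{-2r}\le\frac{2r}\tau\mu+\frac\mu2\le\frac{3r}\tau\mu.
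\]
In both cases $\E|R|\le\mu/100$.

Put $Z=(W_\tau,T_p,U,X_{\overline U},I')$. Then $H(X\mid Z)\ge0.95\mu$. By subadditivity over the coordinates in $U$ and concavity,
\[
H(R,X_R\mid Z)\le\bigl(h(0.01)+0.01\bigr)\mu\le0.1\mu.
\]
So $Z'=(Z,R,X_R)$ satisfies $H(X_U\mid Z')\ge0.85\mu$. Let $\varepsilon_j$ be the error of the best guess for $X_j$ given $Z'$. Then $\E\sum_{j\in U}h(\varepsilon_j)\ge0.85\mu$. Since $h(1/4)<0.85$, concavity gives $\E\sum_{j\in U}\varepsilon_j\ge\mu/4$.

Finally, $Z'$ determines $W_{\tau'}$. Indeed, for $i\in I'$, the value $Y_i(X)$ is the position of the first term contained in $X_{\overline U\cup R}$. Guessing from less information cannot reduce the error, so
\[
pn\err(\tau',p)\ge\mu/4\ge2^{-r-1}pn.
\]
Monotonicity in $p$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lists}]
Since $H(X)\ge(1-\psi)n$, the left side of~\eqref{eq:area} is at least $(p-\psi)n$ at $\tau=0$. Thus $\ent(0,10\psi)\ge0.9$, and $\err(0,10\psi)\ge1/4$ by~\eqref{eq:compare}.

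Apply case (a) of Lemma~\ref{lem:step}. Then apply case (b) with $r=r_0,r_0+1,\dots,r_1-1$, where $r_0=\lceil L/\eta\rceil\ge4$, stopping as soon as $\tau\ge\ln(2/\eta)$. We have
\[
\prod_{r=r_0}^{r_1-1}\Bigl(1+\frac1{300r}\Bigr)\ge(r_1/r_0)^{1/300},
\]
so $r_1\le(L/\eta)^{O(1)}$. Altogether the erasure rate is multiplied by $2^{(L/\eta)^{O(1)}}$. Choose $C$ so large that this rate stays below $1/2$ and $\psi\le\eta2^{-r_1-2}$. At the final time $\tau$ we have $\err(\tau,1/2)\ge2^{-r_1}$. By~\eqref{eq:area} with $p=1$ and~\eqref{eq:compare},
\[
H(X\mid W_\tau)\ge\tfrac n2\ent(\tau,1/2)\ge2^{-r_1}n.
\]
Each list is missing from $I_\tau$ independently with probability at most $\eta/2$. By Chebyshev's inequality, more than $\eta M$ lists are missing with probability at most $2/(\eta M)\le2^{-r_1-1}$. Hence some value of $W_\tau$ has at most $\eta M$ missing lists and leaves $X$ with entropy at least $2^{-r_1-1}n\ge\psi n$. Let $B'$ be the set of points of $B$ consistent with this value.
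\end{proof}

\section{Sparsification}\label{sec:sparse}

From now on we represent a clause by the pattern that falsifies it. A CNF is then a family of patterns, and an assignment \emph{violates} a clause if it contains it. The \emph{degree} of a CNF is the largest number of its clauses that contain a given literal. We write $\sat(G)$ for the set of satisfying assignments of $G$.

\subsection{An online procedure}

We need a form of the Sparsification Lemma in which we choose the order in which clauses arrive. The branching rule below is that of Impagliazzo, Paturi, and Zane~\cite{IPZ}, and the degree bound $b^{O(b)}$ is that of Calabro, Impagliazzo, and Paturi~\cite{CIP}. Disjoint pieces were obtained in~\cite{DHMTW}. Weights and fingerprints come from the container method (see~\cite{CS}); fingerprints are also used in~\cite{LZ}.

Fix $b\ge2$, $0<\delta\le1/(4b)$, and an unknown point $a\in\Q^m$. We maintain a CNF $\Phi$ and a pattern $\varphi\subseteq a$, called the \emph{fingerprint}. Both are initially empty. A \emph{query} to a pattern $\lambda$ reveals whether $\lambda\subseteq a$, and if so adds its literals to $\varphi$. For nonempty $\lambda$ and $|\lambda|<j\le b$ put
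\[
w_j(\lambda)=\delta^{j-|\lambda|}\cdot\bigl|\{c\in\Phi:|c|=j,\ \lambda\subseteq c\}\bigr|.
\]
For a pattern $c\not\subseteq a$ of size $j\le b$, the procedure $\Ins(c)$ is as follows.
\begin{enumerate}
\item If $c$ contains a member of $\Phi$, stop.
\item If $w_j(\lambda)\le1/(4b)$ for all nonempty $\lambda\subsetneq c$, delete the members of $\Phi$ that contain $c$, add $c$, and stop.
\item Otherwise query the first nonempty $\lambda\subsetneq c$ with $w_j(\lambda)>1/(4b)$. If $\lambda\not\subseteq a$, call $\Ins(\lambda)$. If $\lambda\subseteq a$, list the patterns $c'\in\Phi\cup\{c\}$ of size $j$ that contain $\lambda$, and then call $\Ins(c'\setminus\lambda)$ for each of them.
\end{enumerate}
The arguments of the recursive calls are not contained in $a$ and are smaller than $c$. So the recursion has depth at most $b$.

\begin{lemma}\label{lem:insert}
Throughout any sequence of calls to $\Ins$:
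\begin{enumerate}
\item $\Phi$ is an antichain satisfied by $a$, and each member is a subset of the argument of an outermost call. From the end of $\Ins(c)$ onwards, $c$ contains a member of $\Phi$.
\item $w_j(\lambda)\le1/(2b)$ for all $j$ and $\lambda$, and $\Phi$ has degree at most $\delta^{1-b}$.
\item At most $4\delta^{1-b}m$ patterns are ever added to $\Phi$.
\item The queries in step 3 add at most $16b^3\delta m$ literals to $\varphi$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first item follows by induction, since a member is deleted only in favor of a subset. An addition raises $w_j(\lambda)$ by at most $\delta$, and only when $w_j(\lambda)\le1/(4b)$. Hence $w_j(\lambda)\le1/(2b)$, and $\sum_jw_j(\lambda)\le1/2$.

Let the \emph{weight} of a pattern $c$ be $\delta^{|c|}$. The members containing a literal $i$ have total weight $\delta$ if $\{i\}\in\Phi$, and at most $\delta/2$ otherwise. This gives the degree bound, and shows that $\Phi$ has weight at most $2\delta m$. Adding $c$ deletes weight $\delta^{|c|}\sum_jw_j(c)\le\delta^{|c|}/2$. Thus the total weight ever added is at most $4\delta m$, which proves the third item.

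Consider a call in which the query to $\lambda$ is answered positively. Let $\mathcal P$ consist of the patterns $c'\setminus\lambda$, where $c'$ ranges over the listed members of $\Phi$. Its weight is $w_j(\lambda)>1/(4b)$. Since $\Phi$ is an antichain, no pattern in $\mathcal P$ contains a member of $\Phi$ at the start of the call. All of them do at its end. For any pattern $e$, the patterns in $\mathcal P$ containing $e$ have weight at most $\delta^{|e|}$. Indeed, if there are any, then either $e\in\mathcal P$ is the only one, or their weight is $\delta^{|e|}w_j(\lambda\cup e)$. So the call adds weight more than $1/(4b)$.

Each addition lies in at most $b$ nested calls. Hence there are at most $b\cdot4b\cdot4\delta m$ positive answers, and each contributes at most $b$ literals.
\end{proof}

A \emph{strategy} for a $b$-CNF $G$ is a deterministic procedure that accesses $a\in\sat(G)$ only through queries. It may call $\Ins$ on patterns of size at most $b$ that are not contained in $a$. It may also query a single literal $i$, provided that it calls $\Ins(\{i\})$ after a negative answer. It must end in a state where every clause of $G$ contains a member of $\Phi$.

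\begin{lemma}\label{lem:partition}
As $(\varphi,\Phi)$ ranges over the final states of a strategy, the sets $\{a\in\sat(\Phi):\varphi\subseteq a\}$ partition $\sat(G)$. Distinct parts have distinct fingerprints.
\end{lemma}

\begin{proof}
Each $a\in\sat(G)$ lies in the set given by its own final state. Any $a'$ in that set satisfies $G$. It also gives the same answers as $a$, since a positively answered pattern lies in $\varphi$ and a negatively answered one contains a member of $\Phi$. So the sets form a partition. If two runs first differ at a query to $\lambda$, then exactly one of the two fingerprints contains $\lambda$.
\end{proof}

\begin{corollary}\label{cor:sparse}
For large $k$, every $k$-CNF in $3n$ variables is, as a function, a sum of at most $2^{n/k}$ $k$-CNFs of degree at most $k^{6k}$.
\end{corollary}

\begin{proof}
Insert the clauses one by one, with $b=k$ and $\delta=k^{-6}$, and express the condition $\varphi\subseteq a$ by unit clauses. A fingerprint contains at most $48n/k^3$ of the $6n$ literals. So there are at most $2^{6n\,h(8/k^3)}\le2^{n/k}$ fingerprints.
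\end{proof}

\subsection{Describing the pieces}

In the application, $G$ ranges over subfamilies of a fixed CNF $\mathcal U$. We want to learn each clause of a piece from \emph{any} clause of $G$ that passes a suitable test. The tests must have a much shorter description than the clauses themselves.

\begin{definition}
A \emph{probe} is a map $\pi$ from a subfamily of $\mathcal U$ to patterns. For $G\subseteq\mathcal U$ we write $\pi(G)=c$ if $G$ meets the domain of $\pi$ and $\pi$ maps the whole intersection to $c$. A \emph{scheme} consists of a pattern $q$ and probes $\pi_1,\dots,\pi_M$. If all $\pi_i(G)$ are defined, the \emph{piece} of the scheme on $G$ is the set of assignments that contain $q$ and contain none of the patterns $\pi_i(G)$.
\end{definition}

\begin{theorem}\label{thm:schemes}
Fix $0<\alpha<1$. Let $b\ge2$ and $\Delta\ge4$, and let $\mathcal U$ be a $b$-CNF in $m$ variables of degree at most $\Delta$. There is a set of at most $(\log\Delta)^{2^{O(b^2)}m}$ schemes, each with at most $b^{O(b)}m$ probes, such that for every $G\subseteq\mathcal U$ the set $\sat(G)$ is a disjoint union of at most $2^{\alpha m}$ pieces of these schemes on $G$. The implied constants depend only on $\alpha$.
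\end{theorem}

Naming the clauses directly would cost a multiple of $\log\Delta$ bits per variable. A scheme costs only a multiple of $\log\log\Delta$.

\begin{proof}
We may assume that $\Delta$ is a power of two and that $\Delta\le4^m$. Choose $0<\varepsilon<1/2$ with $2h(\varepsilon)\le\alpha$, and put $\delta=\varepsilon/(16b^3)$. We describe a strategy for $G$. Whenever it has a choice, it takes the first valid option.

The strategy maintains a pattern $\zeta\subseteq\varphi$, initially empty. The \emph{residue} of a clause $C$ is $C\setminus\zeta$. Residues of clauses of $G$ are not contained in $a$, so they are nonempty and may be inserted. A clause of $G$ is \emph{open} if it contains no member of $\Phi$. While there are open clauses, take a maximal family $\mathcal M$ of pairwise disjoint residues of open clauses. If $|\mathcal M|\le\varepsilon m/b^2$, perform a \emph{clean-up}. Otherwise perform a \emph{round}.

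\smallskip\noindent\emph{Clean-ups.}
Query each literal in $\bigcup\mathcal M$. Add the true ones to $\zeta$ and insert the false ones. By maximality, every clause that remains open loses a literal of its residue. So there are at most $b$ clean-ups, and they add at most $\varepsilon m$ literals to $\varphi$.

\smallskip\noindent\emph{Rounds.}
We first find a set $W$ of literals that contains no member of $\Phi$ but contains many members of $\mathcal M$. Let $W_0$ contain each literal independently with probability $\delta'=2^{-b}\delta$. Obtain $W$ by removing the literals of all members of $\Phi$ that lie inside $W_0$. A pattern $e\in\mathcal M$ contains no member of $\Phi$. So, given $e\subseteq W_0$, the expected number of members of $\Phi$ that meet $e$ and lie inside $W_0$ is at most
\[
\sum_{\emptyset\ne\lambda\subseteq e}2^{-b}\sum_jw_j(\lambda)\le\frac12.
\]
Thus we can fix a $W$ that contains $\nu\ge(\delta')^b|\mathcal M|/2\ge2^{-O(b^2)}m$ members of $\mathcal M$. Let $E$ be the set of all residues of clauses of $G$ that lie inside $W$. It has degree at most $\Delta$.

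Next we find a fractional matching $(x_e)_{e\in E}$ by the standard doubling procedure. The \emph{load} of a literal $i$ is $\sum_{e\in E,\,e\ni i}x_e$. For $t=0,1,\dots,\log\Delta$, set $x_e=2^t/\Delta$ for each $e\in E$ that has no frozen literal. Then freeze each unfrozen literal $i$ of load at least $1/2$, and record $t_i=t$. Literals that are never frozen get $t_i=\log\Delta$. Loads never exceed $1$. At the end every $e\in E$ has a frozen literal, and
\begin{equation}\label{eq:xe}
x_e=2^{\min_{i\in e}t_i}/\Delta.
\end{equation}
At least $\nu$ literals are frozen, so $\sum_{e\in E}x_e\ge\nu/(2b)$.

Use~\eqref{eq:xe} to define $x_e$ for all nonempty patterns. Let $b'$ be the power of two in $[2b,4b)$. \emph{Mark} each nonempty pattern $e$ with probability $x_e/b'$, pairwise independently. This can be done by thresholding a random affine map over a binary field of size at least $\max(3^m,b'\Delta)$, with a seed of $O(m+\log b)$ bits. Call $e\in E$ \emph{isolated} if it is marked and meets no other marked member of $E$. Since loads are at most $1$, this has probability at least $x_e/(2b')$. Fix a seed with at least $\nu/(4bb')$ isolated patterns, and insert all of them. This ends the round.

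The isolated patterns are pairwise disjoint. None contains a member of $\Phi$ before the round, and all do afterwards. So a round makes at least $2^{-O(b^2)}m$ additions. By Lemma~\ref{lem:insert} there are at most $2^{O(b^2)}$ rounds.

\smallskip\noindent\emph{The schemes.}
The strategy therefore ends, with $|\varphi|\le2\varepsilon m$. By Lemma~\ref{lem:partition} it partitions $\sat(G)$ into at most $2^{2h(\varepsilon)m}\le2^{\alpha m}$ parts. Fix a final state $(\varphi,\Phi)$. Let $q$ consist of $\varphi$ and the negations of the literals $i$ with $\{i\}\in\Phi$.

Each remaining $c\in\Phi$ is a subset of a pattern $e$ that was isolated in some round. Choose $i\in e$, and let $J\subseteq[b]$ be the set of positions of $c$ within $e$, in a fixed order of the literals. Define a probe $\pi$ using the data $\zeta$, $W$, and the marks of that round. Its domain consists of the clauses $C\in\mathcal U$ whose residue is marked, lies inside $W$, and contains $i$. It returns the literals of the residue whose positions are in $J$. Since $e$ was isolated, every clause of $G$ in the domain has residue $e$. Hence $\pi(G)=c$. The resulting scheme has at most $2m\delta^{1-b}=b^{O(b)}m$ probes, and its piece is the given part.

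To specify the scheme we do not need to know $G$. It suffices to give $q$, the data $\zeta$, $W$, $(t_i)$ and the seed for each round, and the set of triples $(\text{round},i,J)$. This takes $2^{O(b^2)}m\log\log\Delta$ bits.
\end{proof}

\section{Depth-3 circuits}

\subsection{The hard function}\label{sec:function}

Like the function in~\cite{OAI}, ours combines linear hashing with polynomial evaluation. We need only near-orthogonality, which comes from the powering construction of Alon, Goldreich, H{\aa}stad, and Peralta~\cite{AGHP}.

Let $\ell=2\cdot3^t\le n$. The polynomial $z^\ell+z^{\ell/2}+1$ is irreducible over $\bbF_2$~\cite{vL}, and we use it to identify $\Q^\ell$ with $\bbF_{2^\ell}$. For $u\in\Q^n$, split the coordinates into $\ell$ \emph{blocks} by their index modulo $\ell$, and let $\hat u\in\Q^\ell$ be the vector of block parities. For $u,v,y\in\Q^n$ define
\[
f_{n,\ell}(u,v,y)=\IP\Bigl(\hat v,\ \sum_{i=1}^ny_i\,\hat u^{\,i}\Bigr).
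\]
Here $\IP$ is the inner product modulo $2$, and the sum is computed in $\bbF_{2^\ell}$. We write $x=(u,v)$.

\begin{lemma}\label{lem:orth}
Let $A$ be a set of $x$-variables that meets all but $r$ of the $2\ell$ blocks. Fix the other $x$-variables arbitrarily, and let $g_y\colon\Q^A\to\{\pm1\}$ be the restriction of $(-1)^{f_{n,\ell}}$ given by $y$. Then $|\langle g_y,g_{y'}\rangle|\le n2^{r-\ell}$ for $y\ne y'$.
\end{lemma}

\begin{proof}
The vectors $\hat u$ and $\hat v$ are independent and uniform on subcubes of codimensions $r_1$ and $r_2$, where $r_1+r_2=r$. The polynomial $P(z)=\sum_i(y_i+y_i')z^i$ is non-constant and has degree at most $n$. The average of $g_yg_{y'}$ over $\hat v$ vanishes unless $P(\hat u)$ is zero on all free coordinates of $\hat v$. This happens for at most $n2^{r_2}$ of the $2^{\ell-r_1}$ values of $\hat u$.
\end{proof}

\subsection{Reducing the width}\label{sec:width}

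The first two steps of the next proof are a continuous form of the signed expansion and mass bound of OpenAI~\cite{OAI}. See~\cite{LZ} for a short inductive version due to Chukhin. The terms of this expansion depend on $y$ through too much information for our purposes. The last two steps remove that dependence.

\begin{lemma}\label{lem:width}
Let $k$ be large, and let $1\le b\le\log\log k$ and $d\ge8$ be integers. Let $F(x,y)$ be a $k$-CNF with at most $k^{7k}d$ clauses, and let $g$ be a $\pm1$-valued function with $|\langle F,g\rangle|\ge2^{-d}$. Let $T$ contain each $x$-variable independently with probability $p=b/(32k)$, and put
\[
\gamma=2^{-8d}\Big/\sum_{i\le4d}\binom{|T|}i.
\]
With probability at least $3/4$, there exist
\begin{itemize}
\item a set $A\subseteq T$ with $|T\setminus A|\le7d$,
\item an assignment $\rho$ to the $x$-variables outside $A$, and
\item a subfamily $G\subseteq F$ whose clauses each have at most $b$ variables in $A$,
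\end{itemize}
such that $|\langle G|_{\rho,y},g|_{\rho,y}\rangle|\ge\gamma$ for at least a $\gamma^2k^{-3|T|}$ fraction of all $y$.
\end{lemma}

\begin{proof}
\emph{Step 1: the expansion.}
Let $C_T$ be the set of variables of $C$ in $T$. Call $C$ \emph{wide at} $U\subseteq T$ if $|C_T\setminus U|>b$. A \emph{path} is a sequence $P=(C_1,\dots,C_j)$ of clauses, $j\ge0$, in which $C_i$ is wide at $U_{i-1}$, where $U_i=(C_1)_T\cup\dots\cup(C_i)_T$. Given $\infty=\sigma_0>\sigma_1>\dots>\sigma_j>0$, put $\sigma(C)=\sigma_i$ for the least $i$ such that $C$ is not wide at $U_i$. Put $\sigma(C)=0$ if there is no such $i$.

Fix an input, and let $V$ be the set of clauses it violates. We claim that at this input
\begin{equation}\label{eq:expand}
F=\sum_{\text{paths }P\text{ in }V}(-1)^j\int_{\sigma_1>\dots>\sigma_j>0}\ \prod_{C\in V}e^{-\sigma(C)}\,d\sigma,
\end{equation}
with no integration when $j=0$. Let $N(U)$ be the number of clauses in $V$ that are wide at $U$. With the convention $\infty\cdot0=0$, we have
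\[
F=e^{-\sigma_0(|V|-N(\emptyset))}\,e^{-\sigma_0N(\emptyset)}.
\]
Moreover, for $0<\sigma\le\infty$,
\[
e^{-\sigma N(U)}=1-\sum_{\substack{C\in V\\ \text{wide at }U}}\int_0^\sigma e^{-\sigma'(N(U)-N(U\cup C_T))}\,e^{-\sigma'N(U\cup C_T)}\,d\sigma'.
\]
Substitute this identity repeatedly into the last factor. The process ends because $U$ grows, and it gives~\eqref{eq:expand}.

For a path $P$ write $U=U_j$, and split its integrand as $\omega S$, where
\[
\omega=\mathbf 1[P\text{ lies in }V]\prod_{C\in V,\ C_T\subseteq U}e^{-\sigma(C)},\qquad
S=\prod_{C\in V,\ C_T\not\subseteq U}e^{-\sigma(C)}.
\]
As a function of the input, $\omega$ does not depend on the variables in $T\setminus U$.

\smallskip\noindent\emph{Step 2: the mass.}
The \emph{mass} of an input is $\sum_P2^{|U|}\int\omega\,d\sigma$. We show that for each input its expectation over $T$ is at most $2$.

Put $T_i=T\setminus U_i$, and let $r(T_i)$ be the number of clauses in $V$ with no variable in $T_i$. Each such clause has $\sigma(C)\ge\sigma_i$. So, with $\sigma_{j+1}=0$, a path in $V$ satisfies
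\[
\int\omega\,d\sigma\le\int\exp\Bigl(-\sum_{i=1}^j(\sigma_i-\sigma_{i+1})r(T_i)\Bigr)d\sigma=\prod_{i=1}^j\frac1{r(T_i)}.
\]
Enumerate the pairs $(T,P)$ backwards, starting from $T_j$. Given $T_i$, there are at most $r(T_i)$ choices for $C_i$. Then $T_{i-1}$ is obtained by adding $t>b$ variables of $C_i$, which multiplies the probability of the set by $(p/(1-p))^t$. Hence the paths of length $j$ contribute at most $\vartheta^j$ to the expected mass, where
\[
\vartheta=\sum_{t>b}\binom kt\Bigl(\frac{2p}{1-p}\Bigr)^t\le\sum_{t>b}\Bigl(\frac{4epk}t\Bigr)^t\le\sum_{t\ge2}(e/8)^t\le\frac12.
\]

By Markov's inequality, with probability at least $3/4$ the mass averaged over all inputs is at most $8$. Fix such a $T$, and consider the assignments to all variables outside $T$. At least a $2^{-d-1}$ fraction of them leave $|\langle F,g\rangle|\ge2^{-d-1}$. At most a $2^{-d-2}$ fraction leave average mass above $2^{d+5}$. So we can fix the $x$-variables outside $T$ in such a way that at least a $2^{-d-2}$ fraction of the $y$ leave correlation at least $2^{-d-1}$ and average mass at most $2^{d+5}$. Call these $y$ \emph{good}.

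Fix a good $y$. Multiply~\eqref{eq:expand} by $g$, and average first over $T\setminus U$ and then over $U$. The paths with $|U|>3d$ contribute at most $2^{d+5-3d}\le2^{-d-2}$ in absolute value. Hence there are a path with $|U|\le3d$, a value of $\sigma$, and an assignment to $U$ for which
\begin{equation}\label{eq:soft}
|\langle S,g\rangle|\ge2^{-2d-7}\ge2^{1-3d}
\end{equation}
on the cube $\Q^{T\setminus U}$.

\smallskip\noindent\emph{Step 3: rounding.}
Give each variable in $U_i\setminus U_{i-1}$ the label $1-e^{-\sigma_i}$, and each variable in $T\setminus U$ the label $0$. Put $s_C=1-e^{-\sigma(C)}$. If $|C_T|\le b$, then $s_C=1$. Otherwise $s_C$ is the $(b+1)$-st smallest label in $C_T$. Let $F_U$ be the set of clauses with $1\le|C_T\setminus U|\le b$. Then $S=\prod_{C\in V\cap F_U}(1-s_C)$.

Round each label down to the set
\[
\Gamma=\{0\}\cup\{(1+2^{-b})^{-i}:1\le i<k^2\}.
\]
Define $s'_C$ and $S'$ from the rounded labels by the same rules. The least positive element of $\Gamma$ is below $2^{-b-1}k^{-7k}$, and rounding commutes with order statistics. Therefore
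\begin{equation}\label{eq:round}
0\le2^b(s_C-s'_C)\le s'_C+\tfrac12k^{-7k}.
\end{equation}
Write $1-s_C=(1-s'_C)(1-\theta_C)$ with $\theta_C\in[0,1]$, taking $\theta_C=0$ if $s_C=1$. Then
\[
S=S'\sum_{Z\subseteq T\setminus U}c_Z,\qquad c_Z=\sum_I\prod_{C\in I}(-\theta_C),
\]
where $I$ ranges over the subsets of $V\cap F_U$ with $\bigcup_{C\in I}(C_T\setminus U)=Z$.

On $\Q^{T\setminus U}$, the function $c_Z$ depends only on the variables in $Z$. The sum $\sum_{Z'\subseteq Z}c_{Z'}$ is a product of factors $1-\theta_C$, and so lies in $[0,1]$. M\"obius inversion gives $|c_Z|\le2^{|Z|}$. Furthermore, by~\eqref{eq:round}, at every point
\[
S'\sum_Z2^{|Z|}|c_Z|\le S'\prod_{C\in V\cap F_U}(1+2^b\theta_C)
=\prod_{C\in V\cap F_U}\bigl(1-s'_C+2^b(s_C-s'_C)\bigr)\le e^{d/2}\le2^d.
\]
So the sets with $|Z|>4d$ contribute at most $2^{-3d}$ to~\eqref{eq:soft}, and the other sets contribute at least $2^{-3d}$. Hence there are a set $Z$ with $|Z|\le4d$ and an assignment to $Z$ such that, on the remaining variables $A=T\setminus(U\cup Z)$,
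\[
|\langle S',g\rangle|\ge2^{-7d}\Big/\sum_{i\le4d}\binom{|T|}i\ge2\gamma.
\]

\smallskip\noindent\emph{Step 4: one subformula for many $y$.}
The sets $U$ and $Z$, the assignments to them, and the rounded labels together take at most $(3+2|\Gamma|)^{|T|}\le k^{3|T|}$ values. Fix the value that occurs for the largest number of good $y$. This fixes $A$, $\rho$, $F_U$, and all $s'_C$.

Let $G$ contain each $C\in F_U$ independently with probability $s'_C$. Then $\E_GG=S'$ pointwise. So each retained $y$ satisfies $|\langle G|_{\rho,y},g|_{\rho,y}\rangle|\ge\gamma$ with probability at least $\gamma$. Some $G$ therefore works for at least a $2^{-d-2}k^{-3|T|}\gamma\ge\gamma^2k^{-3|T|}$ fraction of all $y$.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Theorem~\ref{thm:corr}]
Let $c_0$ and $\varepsilon_0$ be small positive absolute constants, fixed below. Put $b=\lfloor c_0\beta(k)\rfloor$ and $p=b/(32k)$. Let $\ell$ be the number of the form $2\cdot3^t$ in $(pn/30,pn/10]$, and let $d=\lceil\varepsilon_0\ell\rceil$. We take $k_0$ so large that $d\ge2n/k$ and $\ell\ge n/k\ge\sqrt n$. Implied constants are absolute and do not depend on $c_0$.

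Put $g=(-1)^{f_{n,\ell}}$. Since $\ell=\Theta(bn/k)$, it suffices to show that no $k$-CNF has correlation more than $2^{-d/2}$ with $g$. Suppose that one does. By Corollary~\ref{cor:sparse}, there is a $k$-CNF $F$ of degree at most $\Delta=k^{6k}$ with $|\langle F,g\rangle|\ge2^{-d}$. It has at most $6n\Delta\le k^{7k}d$ clauses.

\smallskip\noindent\emph{Restriction.}
Choose $T$ as in Lemma~\ref{lem:width}. Each block has at least $9/p$ variables, so $T$ misses it with probability at most $e^{-9}$. By Markov's inequality, each of the events ``$T$ misses at most $\ell/1000$ blocks'' and ``$|T|\le240\ell$'' has probability at least $3/4$. Fix a $T$ for which both events and the conclusion of the lemma hold, and take the resulting $A$, $\rho$, and $G$.

If $\varepsilon_0$ is small enough, then $\gamma\ge2^{-\ell/20}$ and $A$ misses at most $\ell/100$ blocks. Put $m=|A|\le240\ell$ and $g_y=g|_{\rho,y}$. Lemma~\ref{lem:orth} gives
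\begin{equation}\label{eq:orth}
|\langle g_y,g_{y'}\rangle|\le2^{-\ell/2}\qquad(y\ne y').
\end{equation}

Each clause of $G|_\rho$ has an $A$-part of size at most $b$ and a $y$-part of size at most $k$. Let $\mathcal U$ be the family of $A$-parts; it has degree at most $\Delta$. The formula $G_y=G|_{\rho,y}$ is the subfamily of $\mathcal U$ given by the clauses whose $y$-part is contained in $y$. We have $|\langle G_y,g_y\rangle|\ge2^{-\ell/20}$ for at least a $k^{-O(\ell)}$ fraction of all $y$.

\smallskip\noindent\emph{A common scheme.}
Apply Theorem~\ref{thm:schemes} with $\alpha=1/4800$, so that $\alpha m\le\ell/20$. For each of these $y$, some scheme has a piece on $G_y$ whose indicator $\Phi_y$ satisfies $|\langle\Phi_y,g_y\rangle|\ge2^{-\ell/10}$. Hence one scheme $(q,\pi_1,\dots,\pi_M)$ does so for all $y$ in a set $B$ of density at least
\[
k^{-2^{O(b^2)}\ell}\ge2^{-n/\sqrt k}.
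\]
Here we used $\ell\le bn/k$ and $2^{O(b^2)}=k^{o(1)}$.

\smallskip\noindent\emph{Decision lists.}
For each $i$, order the clauses of $G|_\rho$ whose $A$-part is in the domain of $\pi_i$. Let $Y_i$ be the sequence of their $y$-parts. This is a decision list of width $k$. It is defined on $B$, and for $y\in B$ its value $Y_i(y)$ determines $\pi_i(G_y)$.

Add constant lists if necessary, so that the number $M'$ of lists satisfies $\ell\le M'\le b^{O(b)}\ell$. Put
\[
L=\max(2,M'k/n),\qquad \eta=\frac{\ell}{20bM'}.
\]
Then $L/\eta\le b^{O(b)}$. So in Theorem~\ref{thm:lists} we have $\psi\ge2^{-b^{O(b)}}\ge1/\sqrt k$, provided that $c_0$ is small enough. Also $M'\ge\ell\ge k\ge1/\psi$. The theorem gives a set $B'\subseteq B$ with
\begin{equation}\label{eq:big}
|B'|\ge2^{n/\sqrt k}
\end{equation}
on which all but at most $\ell/(20b)$ of the clauses $\pi_i(G_y)$ do not depend on $y$.

\smallskip\noindent\emph{The contradiction.}
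Let $\Phi$ be the indicator of the assignments that contain $q$ and satisfy these common clauses. For $y\in B'$, the other clauses involve at most $\ell/20$ variables. So $\Phi_y$ is a sum of at most $2^{\ell/20}$ functions of the form $\Phi\cdot\mathbf 1_Q$, where $Q$ is a subcube. One of them satisfies $|\langle\Phi\cdot\mathbf 1_Q,g_y\rangle|\ge2^{-\ell/5}$.

Suppose that the same $Q$ serves $K$ values of $y$. Sum the corresponding $g_y$ with suitable signs. By the Cauchy--Schwarz inequality and~\eqref{eq:orth},
\[
K^22^{-2\ell/5}\le\E\Bigl(\sum_y\pm g_y\Bigr)^2\le K+K^22^{-\ell/2},
\]
and so $K\le2^\ell$. There are $3^m$ subcubes. Thus $|B'|\le3^m2^\ell\le2^{O(bn/k)}$, which contradicts~\eqref{eq:big} for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $n'=\lfloor n/4\rfloor$. Given $n$ input bits, let $t$ be the Hamming weight of the first $n-3n'$ of them, and let $\ell=2\cdot3^t$. If $\ell\le n'$, then $f_n$ evaluates $f_{n',\ell}$ on the other $3n'$ bits. Otherwise it outputs $0$. This family is computable in polynomial time and does not depend on $k$.

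For $k\ge k_0$ and $n\ge4k^2$, the function $f_{n',\ell}$ given by Theorem~\ref{thm:corr} is a restriction of $f_n$. Applying that theorem to the empty CNF shows that $f_{n',\ell}$ accepts at least a quarter of its inputs. If a $k$-CNF $F$ satisfies $F\le f_{n',\ell}$, then
\[
\E F=|\langle F,(-1)^{f_{n',\ell}}\rangle|\le2^{-c\beta(k)n'/k}.
\]
Hence $s_3^k(f_n)\ge s_3^k(f_{n',\ell})\ge2^{c\beta(k)n'/k-2}$. The theorem follows, with a smaller constant $c$.
\end{proof}

\section{Conclusion}

For the value of $\ell$ that we use, the bound is tight up to the constant in the exponent. Guessing the parities of $O(\ell+n/k)$ groups of at most $k$ variables shows that $s_3^k(f_{n,\ell})\le2^{O(\ell+n/k)}$. It is open how large $\ell$ can be while $s_3^k(f_{n,\ell})$ remains $2^{\Omega(\ell)}$.

A natural next target is $2^{\Omega(n\log k/k)}$ for constant $k$, which would match the gain known for large bottom fan-in. Our proof loses two exponentials. A sparse $b$-CNF has $b^{O(b)}$ clauses per variable, and the parameter $\psi$ in Theorem~\ref{thm:lists} is exponentially small in a power of this number.

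Two questions raised in~\cite{FGT} remain open. One is to find an explicit hard polynomial of degree $2$. Our argument needs $2^n$ nearly orthogonal restrictions to $m\ll n$ variables, whereas a quadratic polynomial has only $2^{m+1}$ restrictions to a given set of $m$ variables. The other is Valiant's goal of an exponent that does not decay with $k$.

\end{document}
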